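\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\EE}{\mathbb E}

\begin{document}
\title{Damped wave equations on almost every Anosov manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every smooth metric with Anosov geodesic flow, in any dimension, we determine the essential spectral gap of the damped wave equation. Simultaneously for all dampings $a$, it equals $-\frac12\Pr(-2a-\log J^u)$, where $\Pr$ is the topological pressure. In particular, every nontrivial damping gives exponential energy decay for regular data. The same estimate shows that these metrics are quantum uniquely ergodic. The proof uses the fine scales of one fixed smooth metric to randomize the phases of geodesics of logarithmic length.
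\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected manifold without boundary, of dimension $d\geq2$. A smooth Riemannian metric $g$ on $M$ is called \emph{Anosov} if its geodesic flow $\varphi_t$ is Anosov. This is the case whenever $g$ has negative curvature. For $a\in C^\infty(M;\mathbb R)$ we study the equation
\begin{equation}\label{e:wave}
(\partial_t^2-\Delta_g+2a(x)\partial_t)v=0,\qquad (v,\partial_tv)|_{t=0}=(v_0,v_1),
\end{equation}
and its energy $E(v(t))=\frac12\int_M|\partial_tv|^2+|\nabla v|^2$. We write $\cH^s=H^{s+1}\times H^s$ and $\cH=\cH^0$.

Our results hold for almost every metric, in the following sense. Fix a reference metric $\bar g$ and a number $\varepsilon_0>0$. For each $k\geq1$, cover $M$ by $\mathcal O(2^{kd})$ $\bar g$-balls $B(x_{kj},2^{-k})$. Choose $\psi_{kj}\in C^\infty(M;[0,1])$ equal to $1$ on $B(x_{kj},2\cdot2^{-k})$ and supported in $B(x_{kj},3\cdot2^{-k})$, with $\|\psi_{kj}\|_{C^l}\leq C_l2^{kl}$. Let $\omega_{kj}$ be independent random variables with a common smooth density supported in $[-1,1]$. For a smooth symmetric $2$-tensor $g_0$, put
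\begin{equation}\label{e:random}
g_\omega=g_0+\varepsilon_0\sum_{k,j}2^{-k^2}\omega_{kj}\,\psi_{kj}\,\bar g .
\end{equation}
The series converges in $C^\infty$. We say that \emph{almost every Anosov metric} has a property if, for every $g_0$, the probability that $g_\omega$ is an Anosov metric without this property is zero.

This is the notion of prevalence \cite{HSY}. Taking $\bar g=g_0$ and $\varepsilon_0$ small shows that such a property also holds on a $C^\infty$-dense set of Anosov metrics in each conformal class. The metric $g_\omega$ does not depend on any frequency parameter.

\begin{thm}\label{t:energy}
Almost every Anosov metric has the following property. For every smooth $a\geq0$ with $a\not\equiv0$, and every $s>0$, there are $C,\gamma>0$ such that all solutions of \eqref{e:wave} satisfy
\begin{equation}\label{e:decay}
E(v(t))\leq Ce^{-\gamma t}\|(v_0,v_1)\|_{\cH^s}^2,\qquad t\geq0.
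\end{equation}
\end{thm}

\subsection{Eigenvalue problem}
The vector $(v,i\partial_tv)$ evolves by the group $e^{-it\cB}$ on $\cH$, where
\begin{equation}\label{e:B}
\cB=\begin{pmatrix}0&I\\-\Delta_g&-2ia\end{pmatrix}.
\end{equation}
The spectrum of $\cB$ is discrete, lies in a horizontal strip, and is invariant under $\tau\mapsto-\bar\tau$. If $a\geq0$ and $a\not\equiv0$, then $0$ is a simple eigenvalue with eigenvector $(1,0)$, and all other eigenvalues have $\Im\tau<0$; see \cite{Le96}.

Let $\log J^u$ be the rate of volume expansion along the unstable bundle. Define
\begin{equation}\label{e:beta}
\begin{split}
\beta(a)&=-\tfrac12\Pr(-2a-\log J^u)\\
&=\min_\mu\Big\{\int a\,d\mu+\frac12\Big(\int\log J^u\,d\mu-h_{\rm KS}(\mu)\Big)\Big\},
\end{split}
\end{equation}
where $\mu$ runs over the invariant probability measures on $S^*M$. The term in round brackets is nonnegative and vanishes only for the Liouville measure $\mu_L$ \cite{BR}. Hence $\beta(a)>0$ if $a\geq0$ and $a\not\equiv0$.

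Our main result identifies $\beta(a)$ as the essential spectral gap.

\begin{thm}\label{t:gap}
For almost every Anosov metric, and then for every $a\in C^\infty(M;\mathbb R)$,
\[
\limsup_{\tau\in\Sp(\cB),\ |\tau|\to\infty}\Im\tau=-\beta(a).
\]
\end{thm}

For $a\geq0$ with $a\not\equiv0$, it follows that $G=\inf\{-\Im\tau:\tau\in\Sp(\cB)\setminus\{0\}\}$ is positive. We will see that \eqref{e:decay} holds for any $\gamma<2G$ if $s$ is large enough. No rate above $2G$ is possible.

\subsection{Eigenfunctions of the Laplacian}
Our estimates also allow complex pseudodifferential dampings. Letting the damping tend to zero gives quantum unique ergodicity.

\begin{thm}\label{t:que}
Almost every Anosov metric has the following property. Let $\lambda_j\to\infty$ and $\eta_j\to0$. Let $u_j$ be normalized in $L^2$, with spectral support for $\sqrt{-\Delta_g}$ in $\{|\lambda-\lambda_j|\leq\eta_j/\log\lambda_j\}$. Then, for each classical pseudodifferential operator $B$ of order $0$ with principal symbol $b$,
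\[
\langle Bu_j,u_j\rangle\to\int_{S^*M}b\,d\mu_L .
\]
\end{thm}

This covers every sequence of eigenfunctions. Thus the conjecture of Rudnick and Sarnak \cite{RS} holds for almost every negatively curved metric. On surfaces, the condition $\eta_j\to0$ cannot be dropped \cite{EN}.

\subsection{Previous results}
Exponential decay with $s=0$ is equivalent to the geometric control condition; see \cite{Le96}. For $s>0$ and arbitrary damping, \eqref{e:decay} was proved by Jin \cite{Jin} on hyperbolic surfaces, and by Dyatlov, Jin and Nonnenmacher \cite{DJN} on all Anosov surfaces. Both proofs rest on the fractal uncertainty principle \cite{BD,DJ}, which gives a small, non-sharp gap. In higher dimensions this method has given results on semiclassical measures of real and complex hyperbolic manifolds \cite{KM,ADM}.

For variable negative curvature in any dimension, Schenck \cite{Sc} bounded the essential gap from below by $-\Pr(-a-\frac12\log J^u)$. This number is smaller than $\beta(a)$, and it is negative when $a$ is small. Sj\"ostrand \cite{Sj} showed that most eigenvalues lie near the line $\Im\tau=-\int a\,d\mu_L$. Anantharaman \cite{An10} bounded the number of exceptions, and found exceptions in a related arithmetic model. We know of no earlier determination of the essential gap for general damping in negative curvature.

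The form of \eqref{e:beta} is what the diagonal approximation \cite{Berry} predicts. Analogous formulas were conjectured by Jakobson and Naud \cite{JN12} for convex co-compact surfaces, and by Faure and Weich \cite{FW} for generic partially expanding maps.

Quantum unique ergodicity is known for Hecke eigenfunctions on compact arithmetic surfaces \cite{Li}. For general Anosov metrics one has entropy bounds \cite{An08} and, on surfaces, full support \cite{DJN}. See \cite{No26} for a recent survey.

Several of our tools have precedents.
\begin{itemize}
\item Perturbations depending on the frequency were used to randomize phases by Eswarathasan and Rivi\`ere \cite{ER} and by Ingremeau and Vogel \cite{IV}.
\item Gossart \cite{Go} studied flat traces for a random roof function, and Chatterjee and Galkowski \cite{CG} obtained quantum unique ergodicity by adding a random operator to the Laplacian.
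\item The long time parametrix follows B\'erard \cite{Be} and the trace formula follows \cite{DG,JPT}.
\item The use of positivity after averaging over frequencies is in the spirit of \cite{JN10}.
\end{itemize}

\subsection{Organization of the paper}
At frequency $n$, the propagator at time $T=K\log n$ is a sum over geodesics. One level $k$ in \eqref{e:random} has amplitude about $n^{-3/4}$ and spatial scale $2^{-k}=n^{-o(1)}$. Averaging over this level removes the interference between two geodesics, unless each stays within $\mathcal O(2^{-k})$ of the other. A geodesic has only $n^{o(1)}$ such neighbours, however large $K$ is. The diagonal approximation is therefore valid up to a factor $n^{o(1)}$.

Section \ref{s:prelim} proves these two facts and states two estimates on the damped propagator. Sections \ref{s:upper} and \ref{s:lower} prove the estimates. Section \ref{s:proofs} deduces the theorems.

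\section{Preliminaries}\label{s:prelim}

The set of $\omega\in[-1,1]^{\mathbb N}$ for which $g_\omega$ is Anosov is open in the product topology. It is therefore a countable union of closed boxes, each restricting finitely many coordinates. We fix one such box. The corresponding family $\mathscr G$ of metrics is compact in $C^\infty$, and its hyperbolicity constants are uniform. Fix $t_0>0$ smaller than a quarter of the injectivity radius of each $g\in\mathscr G$. We identify $S^*M$ with $(T^*M\setminus0)/\mathbb R_+$, which does not depend on $g$.

\subsection{Dynamics of Anosov geodesic flows}
We use the following standard facts \cite{Kl,Eb}. There are no conjugate points. The unstable bundle is the graph of a bounded symmetric solution $U$ of the Riccati equation. Each nontrivial conjugacy class of $\Gamma=\pi_1(M)$ contains exactly one closed geodesic, and its elements have cyclic centralizers.

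On the universal cover $\widetilde M$, let $r(x,y)$ be the distance and let $\Theta(x,y)\,dr\,d\theta$ be the volume form in polar coordinates about $y$. Then $\partial_r\log\Theta=\Delta_xr$. This function is bounded for $r\geq t_0/2$, and $\Delta_xr-\tr U\to0$ uniformly as $r\to\infty$. For a closed geodesic $\gamma$, let $\ell_\gamma$ be its length and let $J_\gamma=\exp\int_\gamma\tr U$ be its unstable Jacobian.

For $b\in C^\infty(S^*M;\mathbb C)$ put $\beta(b)=-\frac12\Pr(-2\Re b-\log J^u)$. This is $1$-Lipschitz for the supremum norm. The flow is mixing, and thermodynamic formalism \cite{BR,PP} gives the following. For real $b$ and any fixed $\eta>0$, as $T\to\infty$,
\begin{align}
\int_{S^*M}e^{-2\int_0^Tb\circ\varphi_t\,dt}\,d\mu_L&=e^{-2\beta(b)T+o(T)},\label{e:pressure1}\\
\sum_{|\ell_\gamma-T|\leq\eta}J_\gamma^{-1}e^{-2\int_\gamma b}&=e^{-2\beta(b)T+o(T)}.\label{e:pressure2}
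\end{align}
Moreover,
\begin{equation}\label{e:pressure3}
\beta(zb)=z\int b\,d\mu_L+o(z)\qquad\text{as }z\to0\text{ in }\mathbb R.
\end{equation}

\begin{lem}\label{l:geometry}
The following statements hold uniformly for $g\in\mathscr G$.
\begin{enumerate}
\item Let $c:[0,1]\to\widetilde M$ be the geodesic from $y$ to $x$, with length $r\geq t_0/2$. Every derivative of $r$, $c(u)$ and $\dot c(u)$ with respect to $x,y,u$ and the metric is $\mathcal O((1+r)^C)$. The exponent $C$, and the $C^l$ norm in which variations of the metric are measured, depend only on the order of the derivative.
\item For $\gamma\in\Gamma\setminus\{1\}$, the function $D_\gamma(x)=r(\gamma x,x)$ takes its minimum $\ell_\gamma$ on the axis of $\gamma$. There its Hessian in the normal directions is at least $c_0>0$. For every $x$ we have $|\nabla D_\gamma(x)|\geq c_0\min(1,\dist(x,\mathrm{axis}))$.
\end{enumerate}
\end{lem}

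\begin{proof}
Let $Y$ be a normal vector field along a unit speed geodesic. Suppose that $Y$ vanishes at both ends, or that the geodesic is closed and $Y$ is periodic. By the Riccati equation, the index form of $Y$ equals $\int|Y'-UY|^2$. Solutions of $Y'=UY$ decay exponentially in negative time. Duhamel's formula and Young's inequality therefore give
\begin{equation}\label{e:index}
\int|Y'-UY|^2\geq c_0\|Y\|_{H^1}^2 .
\end{equation}
So the Dirichlet problem for the Jacobi operator has an inverse whose norm from $C^0$ to $C^2$ is $\mathcal O((1+r)^2)$. Here the tangential component solves an equation $Y''=F$.

Differentiate the geodesic equation $p$ times with respect to the parameters. The $p$-th variation solves such a Dirichlet problem, and its source is a polynomial in the lower variations. Part (1) follows by induction on $p$.

The normal Hessian of $D_\gamma$ on the axis is the index form of a continuous periodic field, so \eqref{e:index} bounds it from below. Finally, $|\nabla D_\gamma(x)|$ is the distance between the initial and final directions of the geodesic loop at $x$. If it is small, the Anosov closing lemma places $x$ within $C|\nabla D_\gamma(x)|$ of the axis.
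\end{proof}

\subsection{Averaging over one scale}
Fix an integer $K\geq1$. For a large integer $n$ put
\[
T=K\log n,\qquad k=\big\lfloor(\tfrac34\log_2n)^{1/2}\big\rfloor,\qquad\rho=2^{-k},\qquad\delta=\varepsilon_02^{-k^2}.
\]
Then
\[
\log(1/\rho)\asymp\sqrt{\log n},\qquad\rho=n^{-o(1)},\qquad\delta=n^{-3/4+o(1)}.
\]
Write $\psi_j=\psi_{kj}$ and $s_j=\delta\omega_{kj}$, so that
\[
g=g_\omega=g'+\sum_js_j\psi_j\bar g .
\]
The metric $g'$ depends only on the other levels, and $g'\in\mathscr G$ for large $n$. We denote by $\EE'$ the expectation over the level $k$, with the other levels fixed.

We call a function of $s=(s_j)$, and possibly of $x,y$, \emph{tame} if it and its derivatives of each order are bounded by $n^{o(1)}$, uniformly in all other parameters. There are $n^{o(1)}$ variables $s_j$. Hence
\begin{equation}\label{e:stable}
F(s)-F(0)=\mathcal O(n^{-3/4+o(1)})\quad\text{if the derivatives of $F$ are tame.}
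\end{equation}

Let $c$ be a $g'$-geodesic of length between $1$ and $T+2$, which is either closed or has prescribed endpoints. Let $\ell_c(s)$ be the length of the $g$-geodesic in the same homotopy class. By Lemma \ref{l:geometry}, $\ell_c$ is tame. In the closed case, apply the implicit function theorem to $D_\gamma$ on a disc normal to the axis. The first variation formula gives
\[
I_j(c):=\partial_{s_j}\ell_c(0)=\frac12\int_c\psi_j\,\bar g(\dot c,\dot c)\geq0 .
\]
Below, neighbourhoods in $M$ are measured with $\bar g$. By the choice of the $\psi_j$, for every set $\Sigma\subset M$,
\begin{equation}\label{e:detect}
\begin{gathered}
\text{if $c$ leaves the $4\rho$-neighbourhood of $\Sigma$,}\\
\text{then for some $j$ we have $I_j(c)\geq c_0\rho$ and $\psi_j|_\Sigma=0$.}
\end{gathered}
\end{equation}
We write $c\sim c'$ if each of the two curves lies in the $4\rho$-neighbourhood of the other.

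\begin{lem}\label{l:oscillation}
Let $c_1,\dots,c_p$ be geodesics as above, with $p\leq4$. Let $|m_i|\leq n$, and let $\alpha(s)$ be tame. If $|\sum_im_iI_j(c_i)|\geq n^{7/8}$ for some $j$, then for every $N$,
\[
\EE'\Big(\alpha\exp\Big(i\sum_im_i\ell_{c_i}\Big)\Big)=\mathcal O(n^{-N}).
\]
\end{lem}

\begin{proof}
By \eqref{e:stable}, the derivative of the phase in $\omega_{kj}$ is
\[
\delta\sum_im_iI_j(c_i)+\mathcal O(n^{-1/2+o(1)}),
\]
and its modulus is at least $n^{1/8-o(1)}$. The higher derivatives of the phase are $\mathcal O(n^{-1/2+o(1)})$. The density of $\omega_{kj}$ is smooth and compactly supported, so we can integrate by parts repeatedly in this variable.
\end{proof}

\begin{lem}\label{l:count}
Let $\Sigma\subset M$ be a union of at most two $g'$-geodesics of length at most $T+2$. Consider the $g'$-geodesics of length between $1$ and $T+2$ that lie in the $4\rho$-neighbourhood of $\Sigma$. At most $n^{o(1)}$ of them are closed, and at most $n^{o(1)}$ of them join two given points.
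\end{lem}

\begin{proof}
Fix a small $\eta>0$ and cut $\Sigma$ into $\mathcal O(T)$ arcs of length at most $\eta$. Let $c$ be one of the geodesics to be counted, and consider a subarc of $c$ of length $\eta$. This subarc spends time at least $c_0/T$ within distance $4\rho$ of a single arc $\sigma$ of $\Sigma$. So two of its points, at distance at least $c_0/T$ from each other, are $4\rho$-close to $\sigma$.

It follows that the tangent vectors of the subarc are $\mathcal O(T\rho)$-close to tangent vectors of a bounded prolongation of $\sigma$, with one of its two orientations. The flow expands distances at most exponentially. Hence $c$ stays $\eta$-close to the geodesic extending $\sigma$ for a further time
\[
L=c_0\log\frac1{T\rho}\geq c_1\sqrt{\log n}.
\]
Up to a time shift smaller than $\eta$, there are $\mathcal O(T)$ possibilities for the piece that $c$ follows.

Record this choice once in each time interval of length $L$, and record the length of $c$ to within $\eta$. Two geodesics with the same record stay $\mathcal O(\eta)$-close. They are therefore homotopic, freely or with fixed endpoints, and so they coincide. The number of records is at most
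\[
(CT)^{T/L+3}=\exp\mathcal O\big(\sqrt{\log n}\,\log\log n\big)=n^{o(1)}.\qedhere
\]
\end{proof}

The exceptional set of metrics must not depend on the damping. We obtain this from holomorphic dependence on the damping.

\begin{lem}\label{l:polydisc}
Let $X$ be a compact manifold, $l\geq0$ and $\epsilon>0$. There is a neighbourhood $\mathscr U$ of $0$ in $C^\infty(X;\mathbb C)$, contained in $\{\|b\|_{C^l}\leq\epsilon\}$, with the following property. If $F$ is a random continuous holomorphic map from $C^\infty(X;\mathbb C)$ to a Banach space, then
\[
\EE\sup_{b\in\mathscr U}\|F(b)\|^2\leq C\sup_{\|b\|_{C^l}\leq\epsilon}\EE\|F(b)\|^2,
\]
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $e_1,e_2,\dots$ be an orthonormal basis of eigenfunctions of a Laplacian on $X$. Put $R_j=\epsilon/(2j^2\|e_j\|_{C^l})$. Let $\mathscr U$ consist of the smooth functions $\sum z_je_j$ with $|z_j|\leq R_j/(2j^2)$ for all $j$. Since $1/R_j$ grows polynomially, $\mathscr U$ is a neighbourhood of $0$.

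The function $\|F\|^2$ is subharmonic in each $z_j$. Poisson's formula gives, for elements of $\mathscr U$,
\[
\Big\|F\Big(\sum_{j\leq J}z_je_j\Big)\Big\|^2\leq\prod_{j\geq1}\frac{2j^2+1}{2j^2-1}\int_{[0,1]^J}\Big\|F\Big(\sum_{j\leq J}R_je^{2\pi i\theta_j}e_j\Big)\Big\|^2d\theta .
\]
The product converges. The right-hand side does not depend on the $z_j$, and the argument of $F$ in it has $C^l$ norm at most $\epsilon$. Let $J\to\infty$, take expectations, and use Fatou's lemma.
\end{proof}

\subsection{The damped propagator}
Choose a continuous linear quantization $\Op$ from $C^\infty(S^*M)$ to classical pseudodifferential operators of order $0$, independent of $g$. We take the kernels supported within distance $t_0/10$ of the diagonal, and we quantize functions of $x$ as multiplication operators. Put
\[
B=\tfrac12\big(\Op(b)+\Op(\bar b)^*\big),
\]
with the adjoint taken in $L^2(M,g)$. Then $B$ is complex linear in $b$, is self-adjoint for real $b$, and lifts to $\widetilde M$. Let $\cB_b$ be the operator \eqref{e:B} with $B$ in place of $a$.

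Fix $f\in C_c^\infty((-\frac12,\frac12))$ with $f\geq0$, $f(0)>0$ and $\int f=1$. Set
\[
\Phi_m(\tau)=\int f(t-T)e^{it(m-\tau)}\,dt,\qquad
\Phi_m(\cB_b)=\int f(t-T)e^{imt}e^{-it\cB_b}\,dt .
\]
The operator $\Phi_m(\cB_b)$ is the propagator at time $T$, localized to frequencies $m+\mathcal O(1)$. It is smoothing. The two estimates below are the heart of the paper. Their powers of $n$ do not depend on $K$.

\begin{thm}\label{t:norm}
Almost surely the following holds. For every $K$ and every compact set $\mathscr K\subset C^\infty(S^*M;\mathbb C)$, if $n$ is large enough then
\[
\|\Phi_n(\cB_b)\|_{\cH\to\cH}\leq n^{d+3}e^{-\beta(b)T}\qquad\text{for all }b\in\mathscr K .
\]
\end{thm}

\begin{thm}\label{t:trace}
Almost surely the following holds. For every $K$ and every $a\in C^\infty(M;\mathbb R)$, if $n$ is a large enough power of $2$, there is an integer $m\in[n^{0.99},n]$ with
\[
|\tr\Phi_m(\cB_a)|\geq n^{-1}e^{-\beta(a)T}.
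\]
\end{thm}

\subsection{A convention on errors}\label{s:convention}
Fix $l_0$ such that $\|B\|_{L^2\to L^2}\leq C\|b\|_{C^{l_0}}$. By countability, it suffices to prove both theorems for a fixed $K$ and for $\|b\|_{C^{l_0}}<R$, with $R$ fixed.

All sums below have at most $e^{CT}=n^{CK}$ terms, each of size at most $n^{CK}$. The main terms are at least $n^{-CK}$. Here $C$ depends only on $R$ and $\mathscr G$. We call a quantity \emph{negligible} if it is $\mathcal O(n^{-N})$, where $N=N(K,R)$ is fixed and large enough to beat all these factors.

Reaching this accuracy takes finitely many terms of each expansion and finitely many derivatives. So there is $l=l(K,R)\geq l_0$ such that all our estimates are uniform for smooth $b$ in bounded subsets of $C^l$.

\section{Decay of the damped propagator}\label{s:upper}

\subsection{A parametrix for logarithmic times}
Let $\mathcal E(t)$ solve
\[
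(\partial_t^2-\Delta+2B\partial_t)\mathcal E=0,\qquad\mathcal E(0)=0,\qquad\partial_t\mathcal E(0)=I .
\]
The solution of the damped equation with data $(v_0,v_1)$ is
\begin{equation}\label{e:solution}
v(t)=(\partial_t\mathcal E(t)+2\mathcal E(t)B)v_0+\mathcal E(t)v_1 .
\end{equation}
For $\chi\in C_c^\infty((-\frac12,\frac12))$ put $\mathcal E_\chi=\int\chi(t-T)e^{imt}\mathcal E(t)\,dt$.

We integrate by parts in $t$, and use $\Delta\mathcal E=\partial_t^2\mathcal E+2B\partial_t\mathcal E$ to control $H^1$ norms. Then \eqref{e:solution} gives
\begin{equation}\label{e:reduce}
\|\Phi_m(\cB_b)\|_{\cH\to\cH}\leq Cm^3\sum_{p\leq3}\|\mathcal E_{f^{(p)}}\|_{L^2\to L^2}.
\end{equation}

For $x,y\in\widetilde M$, let $c$ be the geodesic from $y$ to $x$, and define
\[
A(x,y)=\Theta(x,y)^{-1/2}\exp\Big(-\int_cb\Big).
\]
Up to a term from the first $t_0$ units of length, $-\log A$ is the integral of $\frac12\Delta r+b$ along $c$. By Lemma \ref{l:geometry}, its derivatives in $x,y$ and the metric grow at most polynomially in $r$. In particular they are tame for $t_0\leq r\leq T+2$.

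\begin{prop}\label{p:parametrix}
Let $n^{1/2}\leq m\leq n$. Up to a negligible error in $L^\infty$, the kernel of $\mathcal E_\chi$ is
\begin{equation}\label{e:kernel}
m^{\frac{d-3}2}\sum_{\gamma\in\Gamma}\Big(e^{imr}A\,\big(c_d\,\chi(r-T)+m^{-1}q\big)\Big)(\gamma x,y).
\end{equation}
Here $c_d\neq0$ depends only on $d$. The function $q$ is tame, is holomorphic in $b$, and vanishes for $|r-T|\geq\frac12$.
\end{prop}

\begin{proof}
We start from the standard short time construction \cite{DG,Ho}. For $t_0/2\leq t\leq2t_0$, the kernel of $\mathcal E(t)$ is conormal to $\{t=r\}$. Modulo a smooth function it equals
\begin{equation}\label{e:conormal}
\int_{\mathbb R}e^{i\sigma(r-t)}\mathcal A(x,y,\sigma)\,d\sigma,\qquad
\mathcal A\sim\sigma^{\frac{d-3}2}A\sum_{j\geq0}\sigma^{-j}\alpha_j\quad\text{as }\sigma\to+\infty .
\end{equation}
The coefficient $\alpha_0$ is a nonzero constant depending only on $d$. The $\alpha_j$ depend smoothly on $g$ and holomorphically on $b$. There is a similar expansion as $\sigma\to-\infty$, with $b(x,-\xi)$ in place of $b(x,\xi)$. We treat it in the same way.

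The function $A$ satisfies $\partial_rA+(\frac12\Delta r+b(x,d_xr))A=0$. The expansion of a pseudodifferential operator on an oscillating function therefore gives
\[
(-\Delta-\sigma^2-2i\sigma B)(e^{i\sigma r}A\alpha)\sim e^{i\sigma r}A\Big(-2i\sigma\partial_r\alpha+\sum_{j\geq0}\sigma^{-j}Q_j\alpha\Big).
\]
The $Q_j$ are differential operators in $x$. Their coefficients are polynomials in derivatives of $r$, $\log A$, the metric, and the symbol of $B$. The $\alpha_j$ thus satisfy
\[
2i\partial_r\alpha_j=\sum_{p<j}Q_{j-1-p}\alpha_p .
\]
We use these equations to continue the $\alpha_j$ to all $r\geq t_0$, by integration along the geodesic from $y$. By Lemma \ref{l:geometry} and induction on $j$, each $\alpha_j$ and each of its derivatives in $x,y$ and the metric is $\mathcal O((1+r)^C)$.

Keep $N'$ terms of the expansions in \eqref{e:conormal}, cut off to large $|\sigma|$, and multiply by a cutoff to $|t-r|\leq t_0/4$. Sum over $\Gamma$, and call the result $\mathcal E_{N'}(t,x,y)$. At time $t$ this sum has $\mathcal O(e^{Ct})$ terms, and $|A|\leq Ce^{Ct}$. Consequently
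\[
\|(\partial_t^2-\Delta+2B\partial_t)\mathcal E_{N'}\|_{C^{N'-C}}\leq C_{N'}e^{Ct}\qquad\text{for }t\geq t_0,
\]
with derivatives taken in $(t,x)$, uniformly in $y$. The constant $C$ does not depend on $N'$, since the factors that depend on $N'$ are polynomial in $t$. Also, $\mathcal E-\mathcal E_{N'}$ is bounded in $C^{N'-C}$ near $t=t_0$.

The operator $\partial_t$ commutes with the equation. So the energy estimate for each $\partial_t^p(\mathcal E-\mathcal E_{N'})$ has an exponential rate independent of $p$. Using the equation to trade time derivatives for space derivatives, we obtain
\[
|\partial_t^p(\mathcal E-\mathcal E_{N'})|\leq C_{N'}e^{Ct},\qquad p\leq N'-C.
\]
The contribution of this difference to $\mathcal E_\chi$ is $\mathcal O(e^{CT}m^{-N'+C})$. This is negligible for large $N'$.

It remains to integrate $\mathcal E_{N'}$ against $\chi(t-T)e^{imt}$. The phase in $(t,\sigma)$ has a single critical point, $t=r$ and $\sigma=m$. Stationary phase gives \eqref{e:kernel}.
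\end{proof}

\subsection{Proof of Theorem \ref{t:norm}}
Let $\epsilon=1/(4K)$, and let $\mathscr U$ be given by Lemma \ref{l:polydisc} for $X=S^*M$ and the integer $l$ of \S\ref{s:convention}. Fix a smooth $b_0$. Let $m=n$, and let $\chi$ be one of $f,\dots,f^{(3)}$. Denote by $A'$ and $r'$ the functions $A$ and $r$ for the metric $g'$ and the damping $b_0$.

Suppose that $\|b-b_0\|_{C^l}\leq\epsilon$, and fix $x,y$. The nonzero terms of \eqref{e:kernel} correspond to $g'$-geodesics $c$ from $y$ to $x$ in $M$ whose length is within $1$ of $T$. By \eqref{e:stable}, the term of $c$ has the form
\[
n^{\frac{d-3}2}\,e^{\epsilon T}\,|A'_c|\,e^{in\ell_c(s)}\alpha_c(s),\qquad\alpha_c\text{ tame}.
\]
Expand the squared modulus of the sum and apply $\EE'$.

If $c\not\sim c'$, then \eqref{e:detect} gives a $j$ with $n|I_j(c)-I_j(c')|\geq c_0n\rho\geq n^{7/8}$. By Lemma \ref{l:oscillation}, these pairs make a negligible contribution. If $c\sim c'$, we use $2|A'_c||A'_{c'}|\leq|A'_c|^2+|A'_{c'}|^2$ and Lemma \ref{l:count}.

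Integrating in $x$ and $y$ bounds the Hilbert--Schmidt norm. Hence
\[
\EE'\|\mathcal E_\chi\|^2\leq n^{d-3+o(1)}e^{2\epsilon T}S',\qquad
S'=\int_M\int_{\widetilde M}\mathbf 1_{\{|r'-T|\leq1\}}|A'|^2\,dx\,dy .
\]
The operator $\mathcal E_\chi$ is holomorphic in $b$. By Lemma \ref{l:polydisc}, the same bound holds for $\EE'\sup_{b\in b_0+\mathscr U}\|\mathcal E_\chi\|^2$.

The number $S'$ does not depend on the level $k$. By Markov's inequality, the event
\begin{equation}\label{e:event}
\sup_{b\in b_0+\mathscr U}\|\mathcal E_\chi\|^2\leq n^{d-1}e^{2\epsilon T}S'
\end{equation}
fails with probability at most $n^{-2+o(1)}$. By the Borel--Cantelli lemma, almost surely it holds for all large $n$.

We now compare $g'$ with the fixed metric $g$, using \eqref{e:stable}, and pass to polar coordinates. The factor $\Theta^{-1}$ in $|A|^2$ cancels the volume density. By \eqref{e:pressure1},
\[
S'\leq C\int_{T-2}^{T+2}\int_{S^*M}e^{-2\int_0^r\Re b_0\circ\varphi_t\,dt}\,d\mu_L\,dr=n^{o(1)}e^{-2\beta(b_0)T}.
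\]
For $b\in b_0+\mathscr U$ we have $|\beta(b)-\beta(b_0)|\leq\epsilon$, and $e^{\epsilon T}=n^{1/4}$. So \eqref{e:reduce} and \eqref{e:event} give
\[
\|\Phi_n(\cB_b)\|\leq n^{\frac d2+3+o(1)}e^{-\beta(b)T},\qquad b\in b_0+\mathscr U .
\]
Finally, let $b_0$ run over a countable dense set. Finitely many of the sets $b_0+\mathscr U$ cover $\mathscr K$, and the theorem follows.\qed

\section{The trace of the damped propagator}\label{s:lower}

In this section $b\in C^\infty(M;\mathbb C)$, so that $B$ is multiplication by $b$. Let $\mathscr C$ be the set of oriented closed $g'$-geodesics whose length is within $1$ of $T$. For $\gamma\in\mathscr C$, the quantities $\ell_\gamma$, $J_\gamma$ and $\int_\gamma b$ refer to the homotopic closed $g$-geodesic. They are functions of $s$.

\subsection{The trace formula}
\begin{prop}\label{p:trace}
Let $n^{0.99}\leq m\leq n$. Up to a negligible error,
\[
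\tr\Phi_m(\cB_b)=c_d'\sum_{\gamma\in\mathscr C}e^{im\ell_\gamma}A_\gamma(m,b),
\]
where $c_d'\neq0$ depends only on $d$, and
\[
A_\gamma(m,b)=w_\gamma(b)\big(f(\ell_\gamma-T)+m^{-1}q_\gamma\big),\qquad w_\gamma(b)=w_\gamma^0\,e^{-\int_\gamma b}.
\]
The factor $w_\gamma^0$ is positive and equals $n^{\pm o(1)}J_\gamma^{-1/2}$. The function $q_\gamma$ is tame and is holomorphic in $b$. The derivatives of $\log w_\gamma$ in $s$ are tame.
\end{prop}

\begin{proof}
By \eqref{e:solution},
\[
\tr\Phi_m(\cB_b)=2\tr\big(-im\mathcal E_f-\mathcal E_{f'}+b\,\mathcal E_f\big).
\]
Insert \eqref{e:kernel} with $x=y$, and group the elements of $\Gamma$ into conjugacy classes. The class of $\gamma$ contributes an integral over $\Gamma_\gamma\backslash\widetilde M$, where $\Gamma_\gamma$ is the centralizer. The phase of this integral is $mD_\gamma$, and its amplitude is $m^{(d-1)/2}A(\gamma x,x)$ times a tame function. The supports of all these amplitudes have total volume $\mathcal O(e^{CT})$.

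Use a cutoff to the $n^{-1/10}$-neighbourhood of the $g'$-axis of $\gamma$. By \eqref{e:stable}, the $g$-axis lies well inside this neighbourhood. Away from it, Lemma \ref{l:geometry} gives $|\nabla D_\gamma|\geq c_0n^{-1/10}$, and integration by parts shows that the contribution is negligible.

In the neighbourhood, we apply stationary phase in the $d-1$ variables normal to the axis. The critical value is $\ell_\gamma$. The Hessian is tame and positive definite, with a uniform lower bound. So the powers of $m$ cancel, the signature is the same for all $\gamma$, and the coefficients of the expansion are tame.

Apart from the factor $e^{-\int_\gamma b}f(\ell_\gamma-T)$ and a constant, the leading coefficient is the integral of $\Theta^{-1/2}(\det\operatorname{Hess}D_\gamma)^{-1/2}$ over a primitive period of the axis. This is $w_\gamma^0$. On the axis, $\log\Theta(\gamma x,x)=\log J_\gamma+o(T)$, which gives its size.
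\end{proof}

\subsection{Proof of Theorem \ref{t:trace}}
Put $\kappa_m=\frac2n(1-\frac mn)$. In this proof, sums over $m$ and $m'$ run over the integers of $[n^{0.99},n]$ unless other limits are shown. Note that $\sum_m\kappa_m\leq1$. For real $a$, write
\begin{equation}\label{e:split}
\sum_m\kappa_m\Big|\sum_{\gamma\in\mathscr C}e^{im\ell_\gamma}A_\gamma(m,a)\Big|^2=D+Z(a,a).
\end{equation}
Here $D$ collects the pairs $\gamma\sim\gamma'$, and
\[
Z(b,b')=\sum_m\kappa_m\sum_{\gamma\not\sim\gamma'}e^{im(\ell_\gamma-\ell_{\gamma'})}A_\gamma(m,b)\overline{A_{\gamma'}(m,\bar b')}.
\]
The function $Z$ is holomorphic in $(b,b')$. Put $W=\sum_{\gamma\in\mathscr C}w_\gamma(a)^2$ and $A^0_\gamma=w_\gamma(a)f(\ell_\gamma-T)\geq0$. By \eqref{e:pressure2}, both $W$ and $\sum(A_\gamma^0)^2$ equal $n^{\pm o(1)}e^{-2\beta(a)T}$.

\smallskip\noindent\emph{Step 1: neighbouring pairs.}
Lemma \ref{l:count} gives
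\[
\sum_{\gamma\sim\gamma'}w_\gamma(a)w_{\gamma'}(a)\leq n^{o(1)}W .
\]
We may therefore replace $A_\gamma$ by $A_\gamma^0$ in $D$, and add the frequencies $0\leq m<n^{0.99}$, at a total cost of $n^{-0.01+o(1)}W$. The relation $\sim$ is symmetric, so
\[
D=\sum_{\gamma\sim\gamma'}A_\gamma^0A_{\gamma'}^0\,F_n(\ell_\gamma-\ell_{\gamma'})+\mathcal O(n^{-0.01+o(1)}W),
\]
where
\[
F_n(x)=\frac1n+\sum_{m=1}^n\kappa_m\cos mx .
\]
This is the Fej\'er kernel, normalized so that $F_n(0)=1$. It is nonnegative. Keeping only the terms $\gamma=\gamma'$, we get
\begin{equation}\label{e:diagonal}
D\geq n^{-o(1)}W .
\end{equation}

\smallskip\noindent\emph{Step 2: the other pairs.}
Let $\epsilon=10^{-3}/K$ and fix a smooth real $a_0$. Let $w'_\gamma$ be the value of $w_\gamma(a_0)$ at $s=0$, and put $W'=\sum_{\gamma\in\mathscr C}(w'_\gamma)^2$. Suppose that $b$ and $b'$ are $\epsilon$-close to $a_0$ in $C^l$. Then each amplitude in $Z$ equals $n^{0.001}w'_\gamma$ times a tame function.

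The expansion of $|Z|^2$ is a sum over $m,m'$ and over quadruples with $\gamma_1\not\sim\gamma_2$ and $\gamma_3\not\sim\gamma_4$. The phase of a term is
\[
m(\ell_{\gamma_1}-\ell_{\gamma_2})-m'(\ell_{\gamma_3}-\ell_{\gamma_4}).
\]
By Lemma \ref{l:oscillation}, its expectation is negligible unless
\begin{equation}\label{e:resonance}
\big|m\big(I_j(\gamma_1)-I_j(\gamma_2)\big)-m'\big(I_j(\gamma_3)-I_j(\gamma_4)\big)\big|<n^{7/8}\quad\text{for all }j.
\end{equation}
We draw two consequences from \eqref{e:resonance}.

First, $\gamma_1\cup\gamma_4\sim\gamma_2\cup\gamma_3$. Otherwise \eqref{e:detect} would give a $j$ for which the terms of one sign in \eqref{e:resonance} vanish, while those of the other sign add up to at least $c_0n^{0.99}\rho$. By Lemma \ref{l:count}, each of the pairs $(\gamma_1,\gamma_4)$ and $(\gamma_2,\gamma_3)$ then determines the other up to $n^{o(1)}$ choices. The sum of $w'_{\gamma_1}w'_{\gamma_2}w'_{\gamma_3}w'_{\gamma_4}$ over all such quadruples is therefore at most $n^{o(1)}(W')^2$.

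Second, since $\gamma_1\not\sim\gamma_2$, there is a $j$ with $|I_j(\gamma_1)-I_j(\gamma_2)|\geq c_0\rho$. Once the quadruple and $m'$ are fixed, \eqref{e:resonance} confines $m$ to an interval of length $\mathcal O(n^{7/8}/\rho)$. The weights $\kappa_m$ on this interval add up to at most $n^{-1/8+o(1)}$.

Together, these two facts give
\[
\EE'|Z(b,b')|^2\leq n^{-1/8+0.004+o(1)}(W')^2 .
\]
We apply Lemma \ref{l:polydisc} with $X=M\sqcup M$, and then Markov's inequality. This gives a neighbourhood $\mathscr U$ of $0$, independent of $a_0$ and $n$, such that
\begin{equation}\label{e:off}
\sup_{b,b'\in a_0+\mathscr U}|Z(b,b')|\leq n^{-0.05}W'
\end{equation}
except with probability $\mathcal O(n^{-0.02})$. These probabilities are summable when $n$ runs over the powers of $2$.

\smallskip\noindent\emph{Step 3: conclusion.}
Almost surely, for every $a_0$ in a countable dense set, \eqref{e:off} holds for all large powers of $2$. Given $a$, choose such an $a_0$ with $a\in a_0+\mathscr U$. Then $W'\leq n^{0.002+o(1)}W$, so $|Z(a,a)|\leq n^{-0.04}W$.

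By \eqref{e:diagonal}, the left-hand side of \eqref{e:split} is at least $n^{-o(1)}e^{-2\beta(a)T}$. The same lower bound then holds for the squared modulus at some $m$. Proposition \ref{p:trace} finishes the proof.\qed

\section{Proof of the theorems}\label{s:proofs}

From now on we fix a metric for which the conclusions of Theorems \ref{t:norm} and \ref{t:trace} hold. The remaining arguments are deterministic.

\subsection{Resolvent estimates}
\begin{thm}\label{t:resolvent}
For every $a\in C^\infty(M;\mathbb R)$ and $\eta>0$ there are $C_0$ and $N$ such that $\cB-\tau$ is invertible, with
\[
\|(\cB-\tau)^{-1}\|_{\cH\to\cH}\leq|\tau|^N,
\]
whenever $|\Re\tau|\geq C_0$ and $\Im\tau\geq-\beta(a)+\eta$.
\end{thm}

\begin{proof}
By symmetry we may assume that $\Re\tau>0$. Since $\cB$ generates a group, we may also assume that $\Im\tau$ is bounded. Choose $K$ with $K\eta\geq d+4$, and an integer $n$ with $|n-\Re\tau|\leq\frac12$.

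The function $f$ is nonnegative and supported in $(-\frac12,\frac12)$. Hence
\[
|\Phi_n(\tau)|\geq c_0e^{T\Im\tau}\geq c_0n^{d+4}e^{-\beta(a)T}.
\]
By Theorem \ref{t:norm}, $\|\Phi_n(\cB)\|\leq\frac12|\Phi_n(\tau)|$ for large $n$. On the other hand,
\[
\Phi_n(\cB)-\Phi_n(\tau)=(\cB-\tau)\Psi,\qquad
\Psi=-i\int f(t-T)e^{int}\int_0^te^{-iu\cB}e^{-i(t-u)\tau}\,du\,dt .
\]
The operator $\Psi$ commutes with $\cB$ and has norm $\mathcal O(e^{CT})$. Therefore
\[
(\cB-\tau)^{-1}=\Psi\big(\Phi_n(\cB)-\Phi_n(\tau)\big)^{-1},
\]
and its norm is $\mathcal O(n^{CK})$.
\end{proof}

\subsection{Spectral gap}
We prove Theorem \ref{t:gap}. By Theorem \ref{t:resolvent}, the upper limit is at most $-\beta(a)$. Suppose it is smaller. Then, for some $\eta>0$, only finitely many eigenvalues have $\Im\tau>-\beta(a)-\eta$.

List the eigenvalues $\tau_j$ with algebraic multiplicity. The resolvent of $\cB$ gains one derivative, so it belongs to the Schatten class of order $d+1$. By Weyl's inequality, $\sum_j\langle\tau_j\rangle^{-d-1}<\infty$.

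The operator $\Phi_m(\cB)$ is of trace class. Its generalized eigenspaces for nonzero eigenvalues are finite dimensional and invariant under $e^{-it\cB}$. They are therefore spanned by generalized eigenvectors of $\cB$. By Lidskii's theorem,
\[
|\tr\Phi_m(\cB)|\leq\sum_j|\Phi_m(\tau_j)|\leq C_N\sum_je^{T\Im\tau_j}\langle m-\Re\tau_j\rangle^{-N}.
\]
For $n^{0.99}\leq m\leq n$, the finitely many exceptional eigenvalues contribute $\mathcal O(n^{-\infty})$. The others contribute
\[
\mathcal O\big(n^{d+1}e^{-(\beta(a)+\eta)T}\big)=\mathcal O\big(n^{d+1-K\eta}e^{-\beta(a)T}\big).
\]
For $K\eta>d+2$ this contradicts Theorem \ref{t:trace}.\qed

\subsection{From resolvent estimate to energy decay}
We prove Theorem \ref{t:energy}. Let $a\geq0$ and $a\not\equiv0$. By Theorem \ref{t:gap}, $0<G\leq\beta(a)$. Let $0<\gamma<2G$.

In the half-plane $\Im\tau\geq-\gamma/2$, the resolvent has only the simple pole at $0$. By Theorem \ref{t:resolvent}, it is $\mathcal O(|\tau|^N)$ at infinity there. Take an integer $p\geq N+2$ and $V\in\mathcal D(\cB^p)=\cH^p$. For $t>0$,
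\[
e^{-it\cB}V=\frac1{2\pi i}\int_{\mathbb R+i}e^{-it\tau}(\tau-2i)^{-p}(\cB-\tau)^{-1}(\cB-2i)^pV\,d\tau .
\]
Move the contour to $\Im\tau=-\gamma/2$. The residue at $0$ is a multiple of $(1,0)$, which has zero energy. This proves \eqref{e:decay} for $s=p$.

The energy does not increase in time. Interpolation with $s=0$ therefore gives \eqref{e:decay} for every $s>0$, with rate $\gamma\min(1,s/p)$.\qed

\subsection{Quantum unique ergodicity}
We prove Theorem \ref{t:que}. Since $u_j\rightharpoonup0$, the limit depends only on the principal symbol. So we may take $b$ real, with $\int b\,d\mu_L=0$, and let $B$ be its self-adjoint quantization from Section \ref{s:prelim}. We drop the index $j$, and choose an integer $n$ with $|n-\lambda|\leq\frac12$.

Let $\langle V,V'\rangle_E=\langle\nabla V_1,\nabla V_1'\rangle+\langle V_2,V_2'\rangle$ be the energy form. With $\Lambda=\sqrt{-\Delta}$, put
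\[
V=2^{-1/2}(\Lambda^{-1}u,u),\qquad H(z)=\langle\Phi_n(\cB_{zb})V,V\rangle_E .
\]
Then $\langle V,V\rangle_E=1$ and $H$ is entire. Since $B$ is self-adjoint, the energy identity gives
\begin{equation}\label{e:trivial}
\log|H(z)|\leq C_bT|\Re z|,
\end{equation}
where $C_b$ depends only on $B$.

Fix $\epsilon>0$. By \eqref{e:pressure3} there is $z_0>0$ with $-\beta(\pm z_0b)\leq\epsilon z_0/2$. Choose $K$ with $\epsilon z_0K/2\geq d+4$. For any fixed $Y$ and large $n$, Theorem \ref{t:norm} gives
\begin{equation}\label{e:sides}
\log|H(z)|\leq\epsilon z_0T\qquad\text{for }\Re z=\pm z_0,\quad|\Im z|\leq Y .
\end{equation}
Write $z=x+iy$. By \eqref{e:trivial} and \eqref{e:sides}, on the boundary of the rectangle $\{0\leq x\leq z_0,\ |y|\leq Y\}$ the function $\log|H|$ is bounded by the harmonic function
\[
\epsilon Tx+C_bTz_0\,\sin\Big(\frac{\pi x}{2z_0}\Big)\frac{\cosh(\pi y/2z_0)}{\cosh(\pi Y/2z_0)}.
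\]
By the maximum principle, the bound holds inside the rectangle as well. The same argument applies for $x\leq0$. If $Y$ is large enough, we obtain $\log|H(z)|\leq2\epsilon T|x|$ for $|z|\leq z_0$. Cauchy's estimate on the circle $|z|=1/(\epsilon T)$ now gives
\begin{equation}\label{e:cauchy}
|H'(0)|\leq e^2\epsilon T .
\end{equation}

It remains to compute $H'(0)$. The spectral support of $u$ has width $o(1/\log n)$. Hence, uniformly for $|t|\leq T+1$ and in the energy norm,
\[
e^{-it\cB_0}V=e^{-it\Lambda}V=e^{-it\lambda}V+o(1).
\]
Also $-i\partial_z\cB_{zb}=\operatorname{diag}(0,-2B)$. Duhamel's formula gives
\[
H'(0)=-\langle Bu,u\rangle\int t\,f(t-T)e^{it(n-\lambda)}\,dt+o(T).
\]
The integral has modulus at least $T/2$. By \eqref{e:cauchy}, $\limsup|\langle Bu_j,u_j\rangle|\leq2e^2\epsilon$. Since $\epsilon$ is arbitrary, the theorem follows.\qed

\subsection{Final remarks}
The sequence $2^{-k^2}$ in \eqref{e:random} can be replaced by any decreasing sequence $e^{-L_k}$ with $L_k/k\to\infty$, $L_{k+1}/L_k\to1$ and $\log L_k=o(k)$. The first condition makes the metric smooth and gives $\rho=n^{-o(1)}$. The second provides a level of amplitude $n^{-3/4+o(1)}$ for every $n$. The third is what Lemma \ref{l:count} needs.

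Our results concern almost every metric, and say nothing about any particular one, such as a metric of constant curvature. We have not shown that the exceptional set is meagre, let alone empty. In particular, we do not prove Theorem \ref{t:energy} for every Anosov metric in dimension $d\geq3$.

\end{document}
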